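\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\bbA{\mathbb{A}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\supp}{supp}

\title{Local pluripotential theory and the Calabi--Yau theorem on Berkovich spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $X$ be a smooth Berkovich space over any complete, nontrivially valued non-Archimedean field. We prove that an upper semicontinuous function which is subharmonic along all curves in $X$ is locally a decreasing limit of functions $k^{-1}\log\max_i|a_i|$, with $a_i$ analytic. It follows that the notions of plurisubharmonicity of Boucksom--Favre--Jonsson, Chambert-Loir--Ducros and Gubler--Rabinoff agree on smooth spaces, wherever they can be compared. We deduce continuity of envelopes and the Calabi--Yau theorem on every smooth compact K\"ahler Berkovich space. The space need not be algebraic, and the residue characteristic is arbitrary.
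\end{abstract}

\tableofcontents

\section*{Introduction.}

\paragraph{Overview.}
A plurisubharmonic (psh) metric on a degeneration of polarized complex manifolds has a limit, which is a metric on a Berkovich space over $\mathbb{C}((t))$. Reboulet \cite{Reb} showed that every non-Archimedean metric of finite energy is such a limit, and that the correspondence can be made isometric. Limits of this kind also describe degenerating Ricci-flat potentials \cite{Li25}.

The two sides of this correspondence rest on very different definitions. A complex psh function is a local object, which one recognizes by restricting it to curves. A non-Archimedean psh metric is \emph{defined} as a decreasing limit of Fubini--Study metrics on an ample line bundle \cite{BFJ16,BE}. This definition does not show that plurisubharmonicity is local, and it has no meaning on a space which is not projective.

Two local definitions have been proposed. Chambert-Loir and Ducros \cite{CLD} use local uniform limits of explicit psh functions. These have Monge--Amp\`ere measures, but approximability is hard to check. Gubler and Rabinoff \cite{GR} ask for subharmonicity along curves. This condition is easy to check, but it comes with neither an approximation theorem nor a Monge--Amp\`ere operator. The definitions were known to agree on curves \cite{Thu} and for piecewise linear functions \cite{GM,GR}. We prove that they agree on all smooth spaces, and we use the resulting local theory to solve the Monge--Amp\`ere equation without assuming projectivity.

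\paragraph{The local theory.}
Let $K$ be a complete, nontrivially valued non-Archimedean field. We call a function on a $K$-analytic space \emph{psh} if it is upper semicontinuous (usc) and subharmonic along all curves, over all extensions of $K$. We call it \emph{tropical} if it has the form $k^{-1}\log\max_i|a_i|$, for finitely many analytic functions $a_i$ with no common zero.

\bigskip\noindent\textbf{Theorem A.}
\emph{Every point of a smooth $K$-analytic space has arbitrarily small open neighbourhoods $W\Subset U$ with the following properties.}
\begin{enumerate}
\item \emph{Every psh function defined near $\overline U$ is, on $W$, the limit of a decreasing net of tropical functions. If it is continuous, it is a uniform limit of tropical functions.}
\item \emph{The usc regularization of the supremum of a family of psh functions, uniformly bounded above near $\overline U$, is psh on $W$.}
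\end{enumerate}

\noindent In particular, the Monge--Amp\`ere operator of \cite{CLD} is defined on all continuous psh functions.

\paragraph{Going beyond projective varieties.}
Let $X$ be smooth and compact. A \emph{semipositive form} $\theta$ is given by continuous psh functions $\rho_\alpha$ on the members of an open cover, such that all differences $\rho_\alpha-\rho_\beta$ are psh. A function $\varphi$ is \emph{$\theta$-psh} if each $\varphi+\rho_\alpha$ is psh. We call $\theta$ \emph{K\"ahler} if continuous $\theta$-psh functions separate the points of $X$.

Ample line bundles give K\"ahler forms. So does an ample class on the special fibre of a formal model, even when it does not lift to $X$ (Proposition \ref{prop_reduction}). This is the kind of K\"ahler structure considered in \cite{KT,Yu}. It exists, for instance, on non-algebraic tori and K3 surfaces with projective reduction.

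\bigskip\noindent\textbf{Theorem B.}
\emph{Let $\theta$ be a K\"ahler form on a smooth compact $K$-analytic space $X$.}
\begin{enumerate}
\item \emph{For every $g\in C^0(X)$, there is a largest $\theta$-psh function below $g$, and it is continuous.}
\item \emph{Every $\theta$-psh function is the limit of a decreasing net of continuous ones.}
\item \emph{If $X$ is projective and $L$ is ample, a metric on $L$ is psh if and only if it is the limit of a decreasing net of Fubini--Study metrics.}
\end{enumerate}

\noindent Our last result is the Calabi--Yau theorem for these spaces. The measures that we allow are those carried by a \emph{thick} compact set (Definition \ref{def_thick}). Skeleta of models are thick.

\bigskip\noindent\textbf{Theorem C.}
\emph{Let $\theta$ be a K\"ahler form on a smooth, compact, connected $K$-analytic space $X$ of dimension $n\geq1$. Let $\mu$ be a positive Radon measure of mass $\int_X\theta^n$, supported on a thick compact set. There is a continuous $\theta$-psh function $\varphi$, unique up to a constant, such that}
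$$(\theta+dd^c\varphi)^n=\mu.$$

\paragraph{Earlier work.}
A non-Archimedean Calabi--Yau theorem was proposed by Kontsevich and Tschinkel \cite{KT}. For ample line bundles over discretely valued fields of residue characteristic zero, Theorems B(1) and C are due to Boucksom--Favre--Jonsson \cite{BFJ16,BFJ15}; see also \cite{BGJKM}. Versions in positive and mixed characteristic, under hypotheses which include resolution of singularities, are in \cite{GJKM,FGK}. Our proofs need no such hypothesis. We claim no priority for the projective case of these two statements taken alone. The main points here are Theorem A and the removal of projectivity. A transcendental Calabi--Yau theorem in a different setting, the valuation space of a fixed complex K\"ahler manifold, is proved in \cite{MW}.

\paragraph{Method.}
We use two devices in place of multiplier ideals. The first replaces a point $x$ by the generic point $x_\delta$ of the ball of radius $\delta$ around it, as in Berkovich's contractions \cite{Ber90}. We show that convergence in energy forces \emph{uniform} convergence at the points $x_\delta$. We then glue the functions $x\mapsto\varphi(x_\delta)$ following Richberg \cite{Ric} and B\l ocki--Ko\l odziej \cite{BK}. This gives continuity of envelopes.

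The second device is a domination inequality whose proof uses only generic complete intersection curves. It therefore applies to functions which are only known to be subharmonic on curves. Together with the differentiability of volumes of Boucksom--Gubler--Martin \cite{BGM}, it gives Theorem A. The energy estimates and the variational scheme are adapted from \cite{Blo,BBGZ,BFJ15}.

\paragraph{Organization of the paper.}
Section \ref{sect_1} sets up charts, gluing and energy. Section \ref{sect_2} proves continuity of envelopes among functions which are already known to be approximable. Section \ref{sect_3} removes this restriction and proves Theorems A and B. Section \ref{sect_4} proves Theorem C and returns to degenerations.

\section{Plurisubharmonic functions and energy.}\label{sect_1}

\subsection{Reminders.}

Analytic spaces are Hausdorff, without boundary, and of pure dimension $n\geq1$. \emph{Smooth} means locally \'etale over $\bbA^n$. An \emph{extension} of $K$ is a complete, algebraically closed valued extension. We identify varieties with their analytifications and write metrics additively. Logarithms are taken in a base belonging to $|K^\times|$, so that rational constants are tropical.

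\begin{defi}
A usc function $u:X\to[-\infty,\infty)$ is \emph{psh} if, for every extension $F$ and every morphism from a connected smooth $F$-analytic curve to $X_F$, the pullback of $u$ is subharmonic in the sense of \cite{Thu} or identically $-\infty$. A function is \emph{approachable} if every point has a neighbourhood on which it is a uniform limit of tropical functions.
\end{defi}

Psh functions form a sheaf. They are stable under sums, maxima, decreasing nets, uniform limits and base change. Approachable functions are continuous and psh. These notions apply to metrics through local trivializations. A \emph{Fubini--Study} (FS) metric on $L$ is one of the form $k^{-1}\log\max_j|s_j|$, where the $s_j\in H^0(kL)$ have no common zero.

Besides potential theory on curves \cite{Thu}, we use the following results.
\begin{itemize}
\item[(F1)] A locally tropical metric on an ample line bundle over a projective variety is induced by a nef model \cite{GM}. Hence it is a uniform limit of FS metrics \cite[\S7]{BE}.

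\item[(F2)] Approachable functions have positive mixed Monge--Amp\`ere measures $dd^cu_1\wedge\dots\wedge dd^cu_n$. These are local, symmetric, multilinear, continuous under uniform convergence, and compatible with base change. On projective varieties, integration by parts holds for uniform limits of FS metrics. Mixed measures of FS metrics are carried by the finitely many points above the generic points of the special fibre of any model inducing them. The measure $(dd^c\log\max(|z_1|,\dots,|z_n|,\delta))^n$ on $\bbA^n$ is the Dirac mass at the Gauss point of radius $\delta$. See \cite{CLD} and \cite[\S8]{BE}.

\item[(F3)] Let $L$ be ample on a geometrically reduced projective variety. Let $\psi$ be a uniform limit of FS metrics and $\kappa$ a continuous function. The relative volume of the sup-norms defined by $\psi+s\kappa$ and $\psi$ on the spaces $H^0(kL)$ has derivative $\int\kappa\,(dd^c\psi)^n$ at $s=0$ \cite[Theorem A]{BGM}.

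\item[(F4)] A psh function is constant near any point where it has a local maximum \cite{GR}. Hence it is constant if the space is compact and connected. This is used only in Section \ref{sect_4}.
\end{itemize}

\subsection{Charts.}

\begin{lemma}\label{lem_chart}
Every point $x$ of a smooth space has arbitrarily small open neighbourhoods $V\Subset U$, with $\overline U$ compact, admitting the following data:
\begin{enumerate}
\item an identification of a neighbourhood of $\overline U$ with an open subset of the smooth locus of a geometrically reduced projective variety $Y$;
\item an ample line bundle $L$ on $Y$ and sections $s_0,\dots,s_n$, such that $s_0\neq0$ and $f=(s_1/s_0,\dots,s_n/s_0)$ is \'etale near $\overline U$;
\item an FS metric $\gamma$ on $L$ and $c>0$, such that $\gamma-\log|s_0|\leq-c$ on $V$, and $\gamma-\log|s_0|\geq c$ outside a compact subset of $U$.
\end{enumerate}
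\end{lemma}

\begin{proof}
Choose an \'etale map to $\bbA^n$ near $x$, and let $y$ be the image of $x$. The germ at $x$ is determined by the finite separable extension $\mathcal H(x)/\mathcal H(y)$ \cite[Theorem 3.4.1]{Ber93}. By Krasner's lemma, this extension comes from the residue field of the scheme point under $y$. So the germ is that of an integral affine scheme $Y^\circ$, \'etale over $\bbA^n$.

After inverting finitely many functions on $Y^\circ$, we can find $a_1,\dots,a_N\in\mathcal O(Y^\circ)$ such that $\max|a_i(x)|<1$ and $\{\max|a_i|\leq1\}$ lies in a prescribed neighbourhood of $x$. We may assume that the $a_i$ generate $\mathcal O(Y^\circ)$, and that the first $n$ are nonzero multiples of the coordinates of $\bbA^n$.

Let $Y\subset\mathbb P^N$ be the closure of $Y^\circ$. Put $L=\mathcal O(1)$, write $a_i=s_i/s_0$, and set $\gamma=\max(\log|s_0|-1,\log|s_1|,\dots,\log|s_N|)$. Take $V=\{\max|a_i|<1-\eta\}$ and $U=\{\max|a_i|<1+\eta\}$ with $\eta>0$ small.
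\end{proof}

We call these data a \emph{chart}. If $|u|\leq M$ on $U$ and $m>M/c$ is an integer, define a metric on $mL$ over $Y$ by
$$\ext_m(u)=\max(u+m\log|s_0|,\ m\gamma)\ \text{ on }U,\qquad \ext_m(u)=m\gamma\ \text{ elsewhere}.$$
It equals $u+m\log|s_0|$ on $V$, and $m\gamma$ outside a compact subset of $U$. It is psh, continuous or approachable whenever $u$ is. The variety $Y$ may be singular away from $U$, and we will have to allow for this.

\subsection{Gluing.}

Until the end of Section \ref{sect_2}, the pair $(X,\theta)$ is of one of two types. We write $\cA=\cA(\theta)$ for the set of functions $\varphi$ such that all $\varphi+\rho_\alpha$ are approachable.
\begin{itemize}
\item[(a)] $X$ is smooth and compact, all $\rho_\alpha$ and $\rho_\alpha-\rho_\beta$ are approachable, and $\cA$ separates points.
\item[(b)] $X$ is a projective variety, possibly singular, and $\theta$ is the curvature of an FS metric on an ample line bundle. Subtracting this metric identifies metrics with functions.
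\end{itemize}
Theorem A will show that every K\"ahler form is of type (a). Charts in $X$ are taken small enough for $\theta$ to have a potential near $\overline U$.

The set $\cA$ is convex, contains the constants, and is stable under maxima and translations. So the functions $C(\varphi_1-\varphi_2)$, with $C>0$ and $\varphi_i\in\cA$, form a vector lattice $\cD$. It is dense in $C^0(X)$ by the Stone--Weierstrass theorem. By truncation, $\cD$ contains \emph{cut-offs}: functions with values in $[0,1]$, equal to $1$ on a given compact set and supported in a given neighbourhood of it. In case (b), cut-offs can be chosen to be rational multiples of differences of FS metrics.

\begin{lemma}\label{lem_glue}
Given a finite open cover $(W_\alpha)$ of $X$ and $M>0$, there are $c,C>0$ with the following property. Let $\varepsilon\in(0,1)$ be rational. Let $u_\alpha$ be approachable $\theta$-psh functions on $W_\alpha$, with $|u_\alpha|\leq M$, and $|u_\alpha-u_\beta|\leq c\varepsilon$ on overlaps. Then there is $\psi\in\cA$ with $|\psi-u_\alpha|\leq C\varepsilon$ on each $W_\alpha$. In case (b), if the $u_\alpha$ define locally tropical metrics, so does $\psi$.
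\end{lemma}

\begin{proof}
Choose cut-offs $\chi_\alpha=C_\alpha(\varphi_{\alpha,1}-\varphi_{\alpha,2})$, supported in $W_\alpha$, with $\max_\alpha\chi_\alpha=1$. Let $\omega$ be the average of the $\varphi_{\alpha,2}$. For a small rational $c>0$, each $\omega+c\chi_\alpha$ is a convex combination of the $\varphi_{\beta,i}$. Put
$$\psi(x)=\max_{\alpha:\,x\in W_\alpha}\big((1-\varepsilon)u_\alpha+\varepsilon(\omega+c\chi_\alpha)\big)(x).$$
A term with $\chi_\alpha(x)=0$ is smaller than a term with $\chi_\beta(x)=1$. So near each point, $\psi$ is the maximum of the terms defined at that point. All the claims follow.
\end{proof}

\begin{corollary}\label{cor_FS}
In case (b), every element of $\cA$ is a uniform limit of FS metrics. In a chart, every approachable function defined near $\overline U$ is a uniform limit on $V$ of tropical functions. In both cases (a) and (b), $\cA$ is closed in $C^0(X)$.
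\end{corollary}

\begin{proof}
For the first claim, glue local tropical approximations by Lemma \ref{lem_glue} and apply (F1). The second follows by applying the first to $\ext_m(u)$. The third follows from the other two.
\end{proof}

\subsection{Energy estimates.}

Write $\theta_\varphi=\theta+dd^c\varphi$ for $\varphi\in\cA$. If $h$ and $-h$ are both approachable, then $dd^ch$ contributes zero to every mixed measure, by positivity and additivity. So the measures $\theta_{\varphi_1}\wedge\dots\wedge\theta_{\varphi_n}$ are globally defined. We put $\MA(\varphi)=\theta_\varphi^n$ and $\vol(\theta)=\int\theta^n$.

Everything in this subsection also holds on $X_F$, for any extension $F$, with the same constants. One uses the pullbacks of the charts and cut-offs of $X$.

\begin{lemma}\label{lem_hodge}
Let $T$ be a product of $n-1$ forms $\theta_\varphi$. The bilinear form $\langle v,w\rangle_T=-\int v\,dd^cw\wedge T$ on $\cD$ is symmetric and positive semidefinite. All mixed measures have mass $\vol(\theta)$.
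\end{lemma}

\begin{proof}
Symmetry in case (b) is (F2). In case (a), choose cut-offs $\chi_\alpha$ with $\max\chi_\alpha=1$, each supported in the set $V$ of a chart. Any $v\geq0$ in $\cD$ is the sum of the functions $v_1=\min(v,C\chi_1)$, $v_2=\min(v-v_1,C\chi_2)$, and so on, for $C$ large. So we may assume that $v=\varphi_1-\varphi_2$ is supported in $V$.

Let $\rho$ be a potential of $\theta$ in the chart. Then $\ext_m(\varphi_1+\rho)-\ext_m(\varphi_2+\rho)$ is the extension of $v$ by zero. Extend the potentials of $w$ and $T$ in the same way. Both $\langle v,w\rangle_T$ and $\langle w,v\rangle_T$ are integrals over $\supp v$, so symmetry on $Y$ gives symmetry on $X$. Taking $v=1$ gives the claim about masses.

Now let $u=\varphi-\psi$ and $s\in\mathbb R$. The measure $\theta_{\max(\varphi,\psi+s)}\wedge T$ agrees with $\theta_\varphi\wedge T$ on $\{u>s\}$, and with $\theta_\psi\wedge T$ on $\{u<s\}$. Comparing masses gives
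$$\int_{\{u>s\}}\theta_\varphi\wedge T\leq\int_{\{u\geq s\}}\theta_\psi\wedge T.$$
Hence $\int_{\{u>s\}}dd^cu\wedge T\leq0$ for almost every $s$. Integrating in $s$ gives $\langle u,u\rangle_T\geq0$.
\end{proof}

Write $\|u\|_T^2=\langle u,u\rangle_T$, and define the energy
$$E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int\varphi\,\theta_\varphi^j\wedge\theta^{n-j}.$$
Along $\varphi_s=\psi+su$, with $u=\varphi-\psi$, integration by parts gives
$$\tfrac{d}{ds}E(\varphi_s)=\int u\,\MA(\varphi_s),\qquad \tfrac{d^2}{ds^2}E(\varphi_s)=-n\|u\|^2_{\theta_{\varphi_s}^{n-1}}.$$
So $E$ is nondecreasing and concave, and
\begin{equation}\label{eq_concave}
\int(\varphi-\psi)\MA(\varphi)\leq E(\varphi)-E(\psi)\leq\int(\varphi-\psi)\MA(\psi).
\end{equation}
Integration by parts also gives, for $\varphi,\omega,\omega'\in\cA$,
\begin{equation}\label{eq_CLN}
\Big|\int\varphi\,(\MA(\omega)-\MA(\omega'))\Big|\leq2n\vol(\theta)\sup|\omega-\omega'|.
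\end{equation}
We measure the defect of concavity by
$$D(\varphi,\psi)=E\big(\tfrac{\varphi+\psi}2\big)-\tfrac12\big(E(\varphi)+E(\psi)\big).$$

\begin{lemma}\label{lem_energy}
If $\varphi,\psi,\omega,\omega'\in\cA$ are bounded by $M$ in absolute value, then
$$\Big|\int(\varphi-\psi)(\MA(\omega)-\MA(\omega'))\Big|\leq C\,D(\varphi,\psi)^{2^{-n}},$$
where $C$ depends only on $M$, $n$ and $\vol(\theta)$.
\end{lemma}

\begin{proof}
Put $u=\varphi-\psi$ and $\eta=(\varphi+\psi)/2$. For $s\in[1/4,3/4]$, the function $\varphi_s$ is the average of $\eta$ and another element of $\cA$. The formula for the second derivative of $E$ therefore gives $\|u\|^2_{\theta_\eta^{n-1}}\leq CD(\varphi,\psi)$.

Let $S$ be a product of $n-2$ forms, and let $\tau$ be $\omega$ or $\omega'$. Then
$$\|u\|^2_{\theta_\tau\wedge S}-\|u\|^2_{\theta_\eta\wedge S}=\langle u,\tau-\eta\rangle_{\theta_\varphi\wedge S}-\langle u,\tau-\eta\rangle_{\theta_\psi\wedge S}\leq C\|u\|_{\theta_\eta\wedge S},$$
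by the Cauchy--Schwarz inequality and the identity $\theta_\varphi+\theta_\psi=2\theta_\eta$. All these norms are bounded in terms of $M$ and $\vol(\theta)$. Replacing the factors $\theta_\eta$ one at a time, we get
$$\|u\|^2_{T_j}\leq CD(\varphi,\psi)^{2^{1-n}},\qquad T_j=\theta_\omega^j\wedge\theta_{\omega'}^{n-1-j}.$$
The integral in the statement equals $-\sum_j\langle u,\omega-\omega'\rangle_{T_j}$. One more application of the Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Continuity of envelopes.}\label{sect_2}

\subsection{Thickening a point.}

Let $f:V\to\bbA^n$ be \'etale and let $W\Subset V$ be open. The map
$$V\times V\to V\times\bbA^n,\qquad(x,y)\mapsto(x,f(y)-f(x)),$$
is \'etale and identifies the diagonal with the zero section. By \cite[Theorem 3.4.1]{Ber93}, it is a local isomorphism along the diagonal. By compactness we get $\delta_0>0$ and a morphism $e$ to $V$, defined near $\overline W\times B_{\delta_0}$, with
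$$e(x,0)=x,\qquad f(e(x,z))=f(x)+z.$$
Here $B_\delta$ is the closed polydisc of radius $\delta$.

For $x\in\overline W$ and $0\leq\delta\leq\delta_0$, the \emph{$\delta$-ball} around $x$ is the image under $e$ of the polydisc of radius $\delta$ over $\mathcal H(x)$. Let $x_\delta$ be the image of its Gauss point. If $a$ is analytic on $V$ and $a\circ e=\sum_\nu a_\nu(x)z^\nu$, then
\begin{equation}\label{eq_taylor}
|a(x_\delta)|=\max_\nu|a_\nu(x)|\,\delta^{|\nu|}.
\end{equation}
The map $(x,\delta)\mapsto x_\delta$ is continuous, and $x_0=x$.

\begin{lemma}\label{lem_ball}
\leavevmode
\begin{enumerate}
\item If $v$ is psh on $V$, then $v(x_\delta)$ is the maximum of $v$ on the $\delta$-ball around $x$. It is a nondecreasing convex function of $\log\delta$.
\item If $v$ is a uniform limit of tropical functions on $V$ and $\delta<\delta_0$, then $x\mapsto v(x_\delta)$ is a uniform limit of tropical functions on $W$.
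\item Given other data $(f',W')$, there is $C\geq1$ such that, for all $x\in\overline W\cap\overline{W'}$ and all small $\delta$, the $\delta$-ball for $f'$ lies in the $C\delta$-ball for $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over an extension of $\mathcal H(x)$, choose a rational point $b$ above the Gauss point of $B_1$. The curve $\zeta\mapsto e(x,\zeta b)$ sends the Gauss point of radius $\delta$ to $x_\delta$. A subharmonic function on a disc is nondecreasing and convex along the ray issuing from the centre. This proves the second claim, and gives $v(x)\leq v(x_\delta)$. Every point of a polydisc lies under a centre of that polydisc over some extension, so the first claim follows.

(2) We may assume that $v$ is tropical, hence bounded below on $\overline W$. The terms in \eqref{eq_taylor} tend to zero uniformly as $|\nu|\to\infty$. So only finitely many of them contribute to $v(x_\delta)$. This gives a tropical function if $\log\delta$ is rational, and a uniform limit of such functions in general.

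(3) By compactness and the Schwarz lemma, $h(z)=f(e'(x,z))-f(x)$ satisfies $|h(z)|\leq C|z|$ for small $z$, uniformly in $x$. The maps $e'(x,\cdot)$ and $e(x,h(\cdot))$ lift the same map through $f$, and they agree at $0$. So they coincide on the connected space $B_\delta$.
\end{proof}

\begin{defi}\label{def_thick}
A compact subset $Z$ of a smooth space is \emph{thick} if, for all $(f,W)$ as above and all small $\delta>0$, we have $x_\delta=x$ for every $x\in Z\cap\overline W$.
\end{defi}

It suffices to check this for finitely many $(f,W)$ such that the sets $W$ cover $Z$. Indeed, if $x_{C\delta}=x$ for $f$, then Lemma \ref{lem_ball}(1),(3) shows that analytic functions have the same absolute value at $x$ and at its $\delta$-thickening for $f'$.

\begin{example}\label{exa_thick}
For $x\in W$ and small $\delta>0$, the point $x_\delta$ is thick, because its $\delta$-ball is that of $x$. So thick points are dense.

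Let $f:V\to\mathbb G_m^n$ be \'etale, and let $S\subset\mathbb G_m^n$ be the set of monomial points. Every compact subset of $f^{-1}(S)$ is thick. Indeed, \eqref{eq_taylor} gives $f(x_\delta)=f(x)$ when $\delta\leq\min_i|f_i(x)|$, and $f$ has discrete fibres. The dual complex of a strictly semistable model, or of an snc model over $\mathbb C[[t]]$, is a finite union of such sets, with $f$ obtained from local coordinates on the model. It is therefore thick.
\end{example}

\subsection{Uniform convergence at thickened points.}

Fix a chart in the smooth locus of $X$, an open set $W\Subset V$, and $\delta\in|K^\times|$ with $\delta<\delta_0$.

\begin{lemma}\label{lem_peak}
There are $M,\lambda>0$ with the following property. For every $x\in\overline W$ there are an extension $F$ and $\omega\in\cA(\theta_F)$, with $|\omega|\leq M$, such that $\MA(\omega)$ has an atom of mass at least $\lambda$ above $x_\delta$. In particular, $\vol(\theta)>0$.
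\end{lemma}

\begin{proof}
Choose an $F$-point $x'$ above $x$. The function
$$w=\log\max(|f_1-f_1(x')|,\dots,|f_n-f_n(x')|,\delta)$$
is bounded on $U_F$, independently of $x$. The map $e(x',\cdot)$ is an open immersion of the open polydisc of radius $\delta_0$. So by (F2), $(dd^cw)^n$ has a unit atom above $x_\delta$.

Let $C(\varphi_1-\varphi_2)$ be a cut-off equal to $1$ on $\overline V$ and supported in $U$. Fix $\varepsilon>0$ with $\varepsilon\sup|w|<1/(2C)$ for all $x$. Put
$$\omega=\max\big(\varphi_1+\varepsilon w-\tfrac1{2C},\ \varphi_2\big)$$
on $U_F$, and $\omega=\varphi_2$ elsewhere. On $V_F$ the first term is the larger one, so $\MA(\omega)\geq\varepsilon^n(dd^cw)^n$ there.
\end{proof}

\begin{prop}\label{prop_uniform}
For every $M$ there is $C$ such that, if $\psi\leq\varphi$ belong to $\cA$ and are bounded by $M$, then
$$\sup_{x\in\overline W}(\varphi-\psi)(x_\delta)\leq C\big(E(\varphi)-E(\psi)\big)^{2^{-n}}.$$
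\end{prop}

\begin{proof}
Let $\Delta=E(\varphi)-E(\psi)$. It is bounded in terms of $M$, and monotonicity of $E$ gives $D(\varphi,\psi)\leq\Delta/2$. Take $\omega$ from Lemma \ref{lem_peak}. By Lemma \ref{lem_energy} on $X_F$ and \eqref{eq_concave},
$$\lambda\,(\varphi-\psi)(x_\delta)\leq\int(\varphi-\psi)\MA(\omega)\leq\int(\varphi-\psi)\MA(\varphi)+C\Delta^{2^{-n}}\leq\Delta+C\Delta^{2^{-n}}.\qedhere$$
\end{proof}

\subsection{Envelopes.}

\begin{theorem}\label{thm_envelope}
Let $g\in C^0(X)$. Consider one of the following situations.
\begin{enumerate}
\item $X$ is smooth, $Z\subset X$ is thick or empty, and $b\in C^0(Z)$.
\item $(X,\theta)$ is of type (b), $Z$ is empty, and some $\varphi_0\in\cA$ satisfies $\varphi_0\leq g$, with equality outside a compact subset $N$ of the smooth locus.
\end{enumerate}
Then the function $P=\sup\{\varphi\in\cA:\ \varphi\leq g,\ \varphi|_Z\leq b\}$ belongs to $\cA$.
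\end{theorem}

\begin{proof}
The family of competitors is stable under maxima. Keeping only those above a fixed competitor, we may assume that it is uniformly bounded.

In the first situation, cover $X$ by finitely many sets $W_\alpha\Subset V_\alpha$ coming from charts, and let $\rho_\alpha$ be potentials of $\theta$. In the second, $P=\varphi_0$ outside $N$. We then choose an open set $W_0$ containing the singular locus, with $\overline{W_0}\cap N=\emptyset$, and cover only $X\setminus W_0$ by charts. Write $x_{\alpha,\delta}$ for the thickening in the chart $\alpha$. For small $\delta\in|K^\times|$, define
$$u_{\alpha}(x)=(P+\rho_\alpha)(x_{\alpha,\delta})-\rho_\alpha(x)\quad\text{on }W_\alpha,$$
and put $u_0=\varphi_0$ on $W_0$.

\medskip\noindent\emph{First step: $u_\alpha$ is approachable and $\theta$-psh.}
Choose competitors $\varphi_j$ whose energies tend to the supremum of $E$ over the family. For any competitor $\varphi$, apply Proposition \ref{prop_uniform} to $\varphi_j\leq\max(\varphi,\varphi_j)$. The resulting bound is independent of $\varphi$ and tends to zero. So $\varphi_j(x_{\alpha,\delta})\to P(x_{\alpha,\delta})$ uniformly on $W_\alpha$. We conclude by Corollary \ref{cor_FS} and Lemma \ref{lem_ball}(2).

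\medskip\noindent\emph{Second step: the $u_\alpha$ almost agree.}
Let $v=\varphi+\rho_\alpha$, with $\varphi$ a competitor, so that $|v|\leq M$ for a fixed $M$. Lemma \ref{lem_ball}(1),(3) gives, for $x\in W_\alpha\cap W_\beta$,
$$v(x_{\beta,\delta})\leq v(x_{\alpha,C\delta})\leq v(x_{\alpha,\delta})+\frac{2M\log C}{\log(\delta_0/\delta)}.$$
Take the supremum over $\varphi$. By continuity and compactness, the potentials change by a uniform $o(1)$ when $x$ is replaced by a thickening, as $\delta\to0$. It follows that $|u_\alpha-u_\beta|\to0$ uniformly on overlaps. This also holds for the index $0$, since $P=\varphi_0$ near $\overline{W_0}$.

\medskip\noindent\emph{Third step: gluing.}
We have $u_\alpha\geq P$ by Lemma \ref{lem_ball}(1). Uniformly as $\delta\to0$, we have $u_\alpha\leq g+o(1)$. On $Z$, we have $u_\alpha=P\leq b$ for small $\delta$. Given a small rational $\varepsilon>0$, take $\delta$ small enough to apply Lemma \ref{lem_glue}. We obtain $\psi\in\cA$ with
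$$P-C\varepsilon\leq\psi\leq g+C\varepsilon,\qquad\psi|_Z\leq b+C\varepsilon,$$
where $C$ does not depend on $\varepsilon$. Then $\psi-C\varepsilon$ is a competitor, so $|\psi-P|\leq C\varepsilon$. Since $\cA$ is closed, $P\in\cA$.
\end{proof}

\section{From curves to tropical functions.}\label{sect_3}

\subsection{Orthogonality and domination.}

In this subsection, $L$ is an ample line bundle on a projective scheme $Y$ of pure dimension $n$. The next lemma is a standard consequence of (F3).

\begin{lemma}\label{lem_orth}
Assume that $Y$ is geometrically reduced. Let $\psi$ be a uniform limit of FS metrics, and let $\kappa\geq0$ be continuous. If every FS metric below $\psi+\kappa$ lies below $\psi$, then $\int\kappa\,(dd^c\psi)^n=0$.
\end{lemma}

\begin{proof}
Let $\sigma\in H^0(kL)$ and $r\in\mathbb Q$ satisfy $k^{-1}\log|\sigma|-r\leq\psi+\kappa$. The maximum of the left-hand side and a sufficiently negative FS metric is an FS metric below $\psi+\kappa$. Hence $k^{-1}\log|\sigma|-r\leq\psi$. So the metrics $\psi+s\kappa$, for $0\leq s\leq1$, all define the same sup-norms. Now apply (F3).
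\end{proof}

In the following inequality, $\Phi$ is not assumed to have a Monge--Amp\`ere measure.

\begin{prop}\label{prop_dom}
Let $\psi,\omega$ be FS metrics and $\Phi$ a psh metric on $L$. Put $u=\max(\Phi-\psi,0)$, and assume that $u\leq M$ and $|\omega-\psi|\leq M$. Then
$$\int u\,(dd^c\omega)^n\leq C\Big(\int u\,(dd^c\psi)^n\Big)^{2^{-n}},$$
where $C$ depends only on $M$, $n$ and $(L^n)$.
\end{prop}

\begin{proof}
Let $T=dd^c\psi_1\wedge\dots\wedge dd^c\psi_{n-1}$, with each $\psi_i\in\{\psi,\omega\}$. We will show that
\begin{equation}\label{eq_step}
\int u\,dd^c\omega\wedge T\leq A+\big(2M(L^n)A\big)^{1/2},\qquad A=\int u\,dd^c\psi\wedge T.
\end{equation}
Since $A\leq M(L^n)$, applying this $n$ times proves the Proposition.

\medskip\noindent\emph{First step: $T$ is represented by a curve.}
Write $\psi_1=k^{-1}\log\max_j|s_j|$. Adjoin to $K$ indeterminates $a_j$ with the Gauss norm, and let $\sigma=\sum a_js_j$. Let $\chi$ be a difference of FS metrics, and $T'$ a product of $n-1$ curvature forms of FS metrics, all defined over $K$. The Poincar\'e--Lelong formula \cite{CLT,CLD} gives
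$$\int\chi\,\big(dd^c\psi_1-k^{-1}\delta_{\operatorname{div}\sigma}\big)\wedge T'=\int\big(\psi_1-k^{-1}\log|\sigma|\big)\,dd^c\chi\wedge T'.$$
Choose a model over the valuation ring of $K$ which induces all these metrics, and on which the $s_j$ generate a model of $kL$. The residues of the $a_j$ are algebraically independent. So, after base change, $\sigma$ vanishes on no component of the special fibre. By (F2), we have $|\sigma|=\max_j|s_j|$ on the support of $dd^c\chi\wedge T'$. The right-hand side therefore vanishes.

The functions $\chi$ span a dense subspace of $C^0(Y)$. So $dd^c\psi_1\wedge T'$ is the direct image of $k^{-1}\delta_{\operatorname{div}\sigma}\wedge T'$. Repeat the construction on the components of $\operatorname{div}\sigma$. We obtain an extension $F$ and an effective rational $1$-cycle $\Sigma=\sum m_i\Sigma_i$ on $Y_F$, with $(L\cdot\Sigma)=(L^n)$, such that $dd^c\tau\wedge T$ is the direct image of $dd^c\tau\wedge\delta_\Sigma$ for $\tau\in\{\psi,\omega\}$.

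\medskip\noindent\emph{Second step: the inequality on a curve.}
In the normalization of $\Sigma_i$, choose the skeleton $\Gamma_i$ of a semistable model on which $\psi$ and $\omega$ are model metrics. The metric $\psi+u=\max(\Phi,\psi)$ is bounded and subharmonic. On each open disc of the complement of $\Gamma_i$, the function $u$ is subharmonic, so it does not increase as one moves away from $\Gamma_i$. Hence $u|_{\Gamma_i}$ is continuous, and its graph Laplacian satisfies $\Delta u+dd^c\psi\geq0$ \cite{Thu}. Since $u\geq0$,
$$\int_{\Gamma_i}|u'|^2=-\int_{\Gamma_i}u\,\Delta u\leq\int_{\Gamma_i}u\,dd^c\psi.$$
For $h=\omega-\psi$, we have $\Delta h=dd^c\omega-dd^c\psi$, and so
$$\int_{\Gamma_i}|h'|^2\leq2M(L\cdot\Sigma_i),\qquad\int_{\Gamma_i}u\,(dd^c\omega-dd^c\psi)=-\int_{\Gamma_i}u'h'.$$
Summing with the weights $m_i$ and using the Cauchy--Schwarz inequality gives \eqref{eq_step}.
\end{proof}

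\subsection{Proof of Theorem A.}

\begin{prop}\label{prop_key}
Fix a chart, and let $h\in C^0(\overline U)$. There is a function $v\leq h$ on $V$, which is a uniform limit of tropical functions, such that every psh function $u\leq h$ on $U$ satisfies $u\leq v$ on $V$.
\end{prop}

\begin{proof}
Let $M=\sup|h|$, take $m>M/c$, and put $g=\ext_m(h)$. Then $g\geq m\gamma$, with equality outside a compact subset of $U$. Let $P$ be the supremum of the approachable metrics on $mL$ lying below $g$. By Theorem \ref{thm_envelope}(2) and Corollary \ref{cor_FS}, $P$ is a uniform limit of FS metrics $\psi_j$, which we may take below $P$. We set $v=P-m\log|s_0|$ on $V$.

Lemma \ref{lem_orth}, with $\kappa=g-P$, gives
$$\int(g-\psi_j)(dd^c\psi_j)^n\longrightarrow\int(g-P)(dd^cP)^n=0.$$
Let $u\leq h$ be psh, and put $\Phi=\ext_m(\max(u,-M))$. This is a psh metric below $g$.

Fix $x\in V$, a small $\delta\in|K^\times|$, and an $F$-point $x'$ above $x$. For a large integer $N$, consider the FS metric
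$$\omega=m\max\Big(\max_{1\leq i\leq n}\log|s_i-f_i(x')s_0|,\ \log|s_0|+\log\delta,\ \gamma-N\Big)$$
on $Y_F$. The last term plays no role on $U_F$. So, as in Lemma \ref{lem_peak}, the measure $(dd^c\omega)^n$ has an atom above $x_\delta$. Proposition \ref{prop_dom} on $Y_F$ gives
$$(\Phi-\psi_j)(x_\delta)\leq C\Big(\int(g-\psi_j)(dd^c\psi_j)^n\Big)^{2^{-n}},$$
with $C$ independent of $j$. Letting $j\to\infty$, we get $u(x_\delta)\leq v(x_\delta)$. By Lemma \ref{lem_ball}(1), $u(x)\leq v(x_\delta)$. Since $v$ is continuous, we conclude by letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem A.]
Take a chart and an open set $W\Subset V$ containing the given point. If $u$ is continuous and psh, then Proposition \ref{prop_key} with $h=u$ gives $v=u$.

More generally, let $u$ be the usc regularization of the supremum of a family of psh functions, uniformly bounded above near $\overline U$. The family may consist of a single function. For every continuous $h\geq u$ on $\overline U$, the Proposition gives $u\leq v\leq h$ on $V$.

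Let $\mathcal T$ be the set of tropical functions on $V$ which are strictly larger than $u$ on $\overline W$. It is nonempty, as it contains large constants. Take $\tau_1,\tau_2\in\mathcal T$, $x\in W$ and $r>u(x)$. By upper semicontinuity and compactness, there are $\eta>0$ and a continuous $h\geq u$ such that $h+2\eta<\min(\tau_1,\tau_2)$ on $\overline W$, and $h(x)+2\eta<r$. Choose a tropical $\tau$ with $v<\tau<v+2\eta$. Then $\tau\in\mathcal T$, it lies below $\tau_1$ and $\tau_2$ on $W$, and $\tau(x)<r$.

So $\mathcal T$ is a decreasing net on $W$, with limit $u$. In particular, $u$ is psh on $W$.
\end{proof}

\subsection{Proof of Theorem B.}

By Theorem A, continuous psh functions on a smooth space are approachable. So every K\"ahler form is of type (a), and $\cA(\theta)$ is the set of all continuous $\theta$-psh functions.

\begin{proof}[Proof of Theorem B.]
Let $P$ be the supremum of the continuous $\theta$-psh functions below $g$. It is continuous and $\theta$-psh, by Theorem \ref{thm_envelope}. To prove (1), we must show that every $\theta$-psh function $\varphi\leq g$ lies below $P$. Suppose not. Replacing $\varphi$ by $\max(\varphi,P)$, we may assume that it is bounded.

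We first move the maximum of $\varphi-P$ into one chart. Choose cut-offs $\chi_\alpha$, each supported in the set $V_\alpha$ of a chart, with $\max\chi_\alpha=1$. Write them as multiples of differences of functions $\omega_1,\dots,\omega_N\in\cA$, normalized so that $\omega_i\leq g$. For $\lambda$ in the open standard simplex, put
$$\varphi_\lambda=\Big(1-\sum\lambda_i\Big)\varphi+\sum\lambda_i\omega_i\leq g,\qquad G(\lambda)=\max_X(\varphi_\lambda-P).$$
The function $G$ is convex, and it is positive near $0$. Choose a point $\lambda$ where $G$ is differentiable and $a=G(\lambda)>0$. At every maximum point $x$ of $\varphi_\lambda-P$, the vector $(\omega_i(x)-\varphi(x))_i$ equals $\nabla G(\lambda)$. So all the $\chi_\alpha$ are constant on the set of maximum points. This compact set is therefore contained in some $V=V_\alpha$.

There are thus an open set $O\Subset V$ and $\eta\in(0,a)$ such that $\varphi_\lambda\leq P+a-2\eta$ outside $O$. Since $\varphi_\lambda$ is usc, we can insert a continuous function $h$ with $\varphi_\lambda\leq h\leq g$, and with $h\leq P+a-2\eta$ outside $O$. Apply Proposition \ref{prop_key}, after adding a potential of $\theta$. It gives a continuous $\theta$-psh function $\psi$ on $V$ with $\varphi_\lambda\leq\psi\leq h$.

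The function $\max(P,\psi-a+\eta)$ equals $P$ on $V\setminus O$. So it extends to an element of $\cA$ below $g$. At a maximum point of $\varphi_\lambda-P$, its value is at least $P+\eta$. This contradicts the definition of $P$, and proves (1).

For (2), let $g$ run through the continuous functions above a given $\theta$-psh function $\varphi$. Their envelopes form a decreasing net, and lie between $\varphi$ and $g$. So they converge to $\varphi$. Finally, (3) follows from (2) and Corollary \ref{cor_FS}, by the argument used for the net $\mathcal T$ above.
\end{proof}

\section{The Calabi--Yau theorem.}\label{sect_4}

Throughout this section, $X$ is smooth, compact and connected. Except in the last subsection, we fix a K\"ahler form $\theta$ on $X$.

\subsection{Envelopes over thick sets.}

\begin{lemma}\label{lem_harnack}
If $z$ is a thick point, there is $C$ such that $\max_X\varphi\leq\varphi(z)+C$ for all $\varphi\in\cA$.
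\end{lemma}

\begin{proof}
For $\varepsilon>0$, the form $\varepsilon\theta$ is K\"ahler. Let $h_\varepsilon$ be the supremum of the functions $\psi\in\cA(\varepsilon\theta)$ with $\psi\leq0$ and $\psi(z)\leq-1$. By Theorem \ref{thm_envelope}, it belongs to $\cA(\varepsilon\theta)$. As $\varepsilon$ decreases to $0$, the $h_\varepsilon$ decrease to a bounded psh function whose value at $z$ is $-1$. By (F4), this function is identically $-1$.

Dini's lemma gives $\varepsilon$ with $h_\varepsilon\leq-1/2$. If $\max\varphi=0$, then $\varepsilon\varphi$ cannot be a competitor for $h_\varepsilon$. So $\varphi(z)>-1/\varepsilon$.
\end{proof}

Let $Z$ be a nonempty thick compact set, and let $b\in C^0(Z)$. Define
$$P_Z(b)=\sup\{\varphi\in\cA:\ \varphi|_Z\leq b\}.$$
The competitors are uniformly bounded above, by Lemma \ref{lem_harnack}. So $P_Z(b)\in\cA$, by Theorem \ref{thm_envelope} with $g$ a large constant. The operator $P_Z$ is $1$-Lipschitz for the supremum norms.

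\begin{prop}\label{prop_support}
The measure $\MA(P_Z(b))$ is supported on $\{z\in Z:\ P_Z(b)(z)=b(z)\}$.
\end{prop}

\begin{proof}
Write $\psi=P_Z(b)$, and let $x$ be outside this closed set. Take a chart with $x\in V$, and a potential $\rho$ of $\theta$. Choose a continuous $\kappa\geq0$, with compact support in $V$, such that $\kappa(x)>0$ and $\psi+\kappa\leq b$ on $Z$.

The metric $\Psi=\ext_m(\psi+\rho)$ is a uniform limit of FS metrics on $Y$. Let $\tau\leq\Psi+\kappa$ be an FS metric. Then $\max(\tau,\Psi)=\Psi$ outside $\supp\kappa$. So $\max(\tau,\Psi)-m\log|s_0|-\rho$ on $V$ glues with $\psi$ to give a competitor for $P_Z(b)$. It follows that $\tau\leq\Psi$. Lemma \ref{lem_orth} and locality now give $\int\kappa\,\MA(\psi)=0$.
\end{proof}

In particular, for a thick point $z$, the function $\omega_z=P_{\{z\}}(0)$ satisfies
\begin{equation}\label{eq_fund}
\omega_z\geq0,\qquad\MA(\omega_z)=\vol(\theta)\,\delta_z.
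\end{equation}

\begin{lemma}\label{lem_uniformharnack}
The constant in Lemma \ref{lem_harnack} can be chosen uniformly for $z\in Z$. Consequently, the functions $\omega_z$, for $z\in Z$, are uniformly bounded.
\end{lemma}

\begin{proof}
Fix $z_0\in Z$. Cover $Z$ by finitely many sets $W$, and choose $\delta$ such that $z_\delta=z$ on each $Z\cap\overline W$. For $z\in Z$, Lemma \ref{lem_peak} gives a function $\omega$ whose Monge--Amp\`ere measure has an atom of mass at least $\lambda$ above $z$. Both $\lambda$ and the bound on $\omega$ are uniform. If $\max\varphi=0$, then \eqref{eq_CLN} and \eqref{eq_fund} give
$$\lambda\,\varphi(z)\geq\int\varphi\,\MA(\omega)\geq\vol(\theta)\,\varphi(z_0)-C.$$
We conclude by applying Lemma \ref{lem_harnack} at $z_0$.
\end{proof}

\subsection{Proof of Theorem C.}

\begin{proof}
Let $Z$ be a thick compact set containing the support of $\mu$, and fix $z_0\in Z$. The functional
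$$\mathcal F(\varphi)=E(\varphi)-\int\varphi\,d\mu$$
on $\cA$ is concave, and invariant under addition of constants.

\medskip\noindent\emph{First step: existence of a maximizer.}
Replacing $\varphi$ by $P_Z(\varphi|_Z)$ increases $\varphi$ and does not change it on $Z$. So it does not decrease $\mathcal F$. We may thus choose a maximizing sequence with $\varphi_j=P_Z(\varphi_j|_Z)$ and $\varphi_j(z_0)=0$. By Lemma \ref{lem_uniformharnack}, the $\varphi_j$ are uniformly bounded above on $X$, and below on $Z$. Since $\varphi_j\geq\min_Z\varphi_j$, they are uniformly bounded on $X$. In particular, $\sup\mathcal F$ is finite, and
$$D(\varphi_i,\varphi_j)\leq\sup\mathcal F-\tfrac12\big(\mathcal F(\varphi_i)+\mathcal F(\varphi_j)\big)\longrightarrow0.$$
Apply Lemma \ref{lem_energy} with $\omega=\omega_z$ and $\omega'=\omega_{z_0}$. By \eqref{eq_fund} and Lemma \ref{lem_uniformharnack},
$$\vol(\theta)\,\sup_Z|\varphi_i-\varphi_j|\leq C\,D(\varphi_i,\varphi_j)^{2^{-n}}.$$
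Since $P_Z$ is $1$-Lipschitz, the $\varphi_j$ converge uniformly on $X$. Their limit $\varphi\in\cA$ maximizes $\mathcal F$, and satisfies $\varphi=P_Z(\varphi|_Z)$.

\medskip\noindent\emph{Second step: the equation.}
For $\chi\in C^0(X)$ and $s>0$, put $\varphi_s=P_Z((\varphi+s\chi)|_Z)$. Using Proposition \ref{prop_support}, then \eqref{eq_concave}, then the maximality of $\varphi$, we find
$$s\int\chi\,\MA(\varphi_s)=\int(\varphi_s-\varphi)\MA(\varphi_s)\leq E(\varphi_s)-E(\varphi)\leq\int(\varphi_s-\varphi)\,d\mu\leq s\int\chi\,d\mu.$$
As $s\to0$, the functions $\varphi_s$ converge uniformly to $\varphi$. Hence $\int\chi\,\MA(\varphi)\leq\int\chi\,d\mu$. This holds for both $\chi$ and $-\chi$, so $\MA(\varphi)=\mu$.

\medskip\noindent\emph{Third step: uniqueness.}
Two solutions $\varphi$ and $\psi$ both maximize $\mathcal F$, by \eqref{eq_concave}. So $D(\varphi,\psi)=0$. By Lemma \ref{lem_energy} and \eqref{eq_fund}, $\varphi-\psi$ takes the same value at any two thick points. These points are dense, so $\varphi-\psi$ is constant.
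\end{proof}

\subsection{Non-projective spaces and degenerations.}

We now check that our notion of K\"ahler form covers the expected non-algebraic examples. Write $K^\circ$ for the valuation ring of $K$.

\begin{prop}\label{prop_reduction}
Suppose that $X$ is the generic fibre of a proper admissible formal $K^\circ$-scheme $\mathfrak X$. Every ample line bundle $H$ on the special fibre of $\mathfrak X$ defines a K\"ahler form on $X$.
\end{prop}

\begin{proof}
By finite presentation, $H$ extends to $\mathfrak X\otimes K^\circ/\pi$ for some $\pi$ with $0<|\pi|<1$. Passing to a power and rescaling the form at the end, we may assume that it is globally generated there. For a section $s$, local lifts define a continuous function $\max(|s|,|\pi|)$ on $X$. The open sets $U_s=\{|s|>|\pi|\}$ cover $X$. We put $\rho_s=-\log|s|$ on $U_s$.

Consider a smooth curve mapping to $U_s$, over an extension, and a point of type $2$ on it. The residue curve at this point is projective, and maps to the special fibre. The function $\rho_s$ is piecewise linear on the curve. Its outgoing slopes are the orders of the rescaled reduction of $s$, which is a rational section of the pullback of $H$. So their sum is the degree of $H$ on the residue curve. This degree is nonnegative and independent of $s$. Hence the $\rho_s$ define a semipositive form $\theta$.

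Let $\mathfrak a$ be a coherent open ideal on $\mathfrak X$. For large $k$, the line bundle $H^k\otimes\mathfrak a\mathcal O$ is ample on the special fibre of the blow-up of $\mathfrak a$. The same slope computation shows that $k^{-1}\log|\mathfrak a|$ is $\theta$-psh. These functions separate the points of $X$.
\end{proof}

Theorem C thus applies to the formal completion of a degeneration of compact complex manifolds whose central fibre is projective, even if the general fibre is not. The measure may be any positive measure of the correct mass on the dual complex of an snc model, for instance the Lebesgue measure on the essential skeleton of a Calabi--Yau degeneration.

Finally, we return to the correspondence of \cite{Reb}. Let $(X,L)$ be a polarized degeneration over the punctured disc, with fixed boundary data, and let $K=\mathbb C((t))$. By \cite[Theorem B]{Reb}, every metric in $\mathcal E^1(L_K^{\mathrm{an}})$ is the non-Archimedean limit of a unique hybrid maximal metric on $L$. Bounded decreasing limits of FS metrics have finite energy. Theorem B(3) therefore gives a local description of the bounded limits.

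\begin{corollary}
A bounded usc metric on $L_K^{\mathrm{an}}$ is the non-Archimedean limit of a hybrid maximal metric on $L$ if and only if it is subharmonic along every analytic curve, over every extension of $K$.
\end{corollary}

\end{document}
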